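\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\prfe}{\hspace*{\fill} $\Box$

\smallskip}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fn}{\mathring{f}}
\newcommand{\uN}{\underline{N}}
\def\g{\gamma}
\def\d{\delta}
\def\ka{\kappa}
\def\La{\Lambda}

\begin{document}
\title{Arbitrarily small black holes at the threshold of collapse
for the spherically symmetric Vlasov-Einstein system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Numerical experiments with a self-gravitating collisionless gas have
consistently shown a mass gap: at the threshold of collapse, black holes
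appear with a positive mass. We prove that this is not a general property
of the Vlasov-Einstein system. For particles of unit rest mass we construct
a family of smooth, spherically symmetric, asymptotically flat initial data
which depends continuously on a parameter $A$ in the Schwartz topology.
For $A<0$ the matter disperses, for $A>0$ a black hole of mass $M(A)$ forms,
and $M(A)\to0$ as $A\to0+$.
\end{abstract}

\section{Introduction}

In Newtonian gravity a collisionless gas does not develop singularities
\cite{Pf}, which makes it a natural matter model for the study of
relativistic collapse. We consider particles of rest mass one in a spherically
symmetric, asymptotically flat space-time with metric
\[
ds^2=-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2 .
\]
For $x,v\in\R^3$ let $r=|x|$, $w=x\cdot v/r$, $L=|x\times v|^2$, and
$E=\sqrt{1+|v|^2}$. The number density $f(t,x,v)=f(t,r,w,L)\geq0$ and the
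metric obey the Vlasov-Einstein system
\[
\partial_tf+e^{\mu-\lambda}\frac vE\cdot\partial_xf
-\left(w\,\partial_t\lambda+e^{\mu-\lambda}E\,\partial_r\mu\right)
\frac xr\cdot\partial_vf=0,
\]
\[
e^{-2\lambda}=1-\frac{2m}{r},\quad \partial_rm=4\pi r^2\rho,\quad
\partial_r(\mu+\lambda)=4\pi re^{2\lambda}(\rho+p),
\]
where $\rho=\int Ef\,dv$, $p=\int w^2f\,dv/E$, and $m(t,0)=\mu(t,\infty)=0$.

We use two known facts. First, a smooth, compactly supported datum $\fn$ with
$2m/r<1$ launches a unique local solution \cite{RR}. This solution stays smooth,
since the differentiated equations are linear in the highest derivatives, and it
is part of the maximal globally hyperbolic development of the datum \cite{Ri}.
Second, a solution on $[0,T[$ extends beyond $T$ if the momenta in the support
of $f$ are bounded over some neighborhood of $(t,r)=(T,0)$ \cite{RRS1}. In
particular, it extends if the matter stays away from the centre.

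Small data disperse \cite{RR}, and suitable large data form black holes
\cite{AKR2}. Suppose that a family of data passes from the first behavior to
the second at a parameter value $A_*$, and let $M(A)$ be the mass of the black
hole. The transition is of type~I if $M(A)$ has a positive limit as $A\to A_*+$,
and of type~II if the limit is zero. For a scalar field Choptuik \cite{Cho}
observed type~II. For the collisionless gas Rein, Rendall, and Schaeffer
\cite{RRS2} found only type~I. So did the later studies \cite{OC,AR}, the study
\cite{AC} of massless particles, and the axially symmetric study \cite{AAR}.
Rein and Rodewis \cite{ReRo} proved the convergence of the scheme used in
\cite{RRS2}, in order to put these findings on a rigorous basis. The question
remained whether the mass gap is a property of the system or only of the families
which had been tested.

We show that the system admits type~II transitions. Our data are smooth, and
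as in \cite{ReRo} they vanish near the centre and near $L=0$. The precise statement
and its limitations are given in Theorem~\ref{main} and the remarks after it.

The mechanism is as follows. Particles of energy $E$ and phase space density $f$
can form a black hole of mass $M$ only if, roughly, $fE^4M^2\geq1$. Since $f$ is
conserved, a small black hole requires a large blue shift. We produce it by a
sequence of ever smaller shells. Each shell falls in, turns around in a state
close to a cluster of circular light orbits with $2m/r=2/3$, and leaves again.
While it turns around, all later shells pass through it. In doing so they are
blue shifted by almost the ratio of its outer to its inner radius. A shell which
turns around at radius $r$ therefore corresponds to a piece of the initial datum
of height $r^{2-o(1)}$ and width $r^{o(1)}$, and such pieces are small in every
$C^j$ norm. A maximum principle, valid for $2m/r<2/3$, shows that the shells
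come from far away and escape again. We then either stop the sequence or end it
with a small collapsing core.

The closest earlier results concern massless particles. Mart\'{\i}n-Garc\'{\i}a and
Gundlach \cite{MG} constructed self-similar solutions with unbounded $f$, and
Rendall and Vel\'azquez \cite{RV} constructed such solutions for which $f$ is a
singular measure. Thresholds of collapse have been analyzed for other models:
Kehle and Unger \cite{KU} found extremal black holes at the threshold for charged
particles, and Cicortas and Rodnianski \cite{CR} found locally naked singularities
there for a scalar field in $2+1$ dimensions with negative cosmological constant.

Several of our tools have predecessors. Clusters of circular orbits go back to
Einstein \cite{Ei}. The use of the blue shift to make a small perturbation collapse
is due to Christodoulou \cite{Chr}. A hierarchy of beams of Vlasov matter was used
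by Moschidis \cite{Mo} for the instability of anti-de Sitter space. Global
existence for outgoing matter was shown by other estimates in \cite{AKR1}.
That the derivatives of the particle flow are controlled through the Jacobi
equation was exploited in \cite{RR}.

In the next section we write the system along ingoing light cones, describe the
shells, and state the main result. Section~3 contains the construction of the
solution up to the last of these cones and the estimates for its initial datum.
In Section~4 we follow the solution beyond that cone and complete the proof.

\section{A cascade of shells---main result}

We use an advanced time $u$, whose level sets are ingoing light cones:
\[
ds^2=-e^{2\beta}N\,du^2+2e^\beta du\,dr+r^2d\Omega^2,\qquad
N=1-\frac{2m}r,\quad y=\ln r,\quad \g=\frac{e^\beta}r .
\]
Here $N$ may be negative, and spheres with $N<0$ are trapped. Relabeling the cones
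multiplies $\g$ by a function of $u$. A particle is described by $y$, by $L$,
and by the momentum $P=p_y>0$. We abbreviate
\[
\theta=\frac L{L+r^2},\qquad X=\frac{L+r^2}{P^2}.
\]
Where $N>0$,
\be\label{PX}
P=\frac{r(E+w)}{\sqrt N},\qquad X=N\,\frac{E-w}{E+w}.
\ee
At each point we introduce a measure on the momenta and three of its moments:
\[
d\nu=\frac{4\pi^2}{r^2}fP\,dP\,dL,\quad k=\int d\nu,\quad
\ka=\int X\,d\nu,\quad \tilde\ka=\int(1-\theta)X\,d\nu .
\]
The field equations $\partial_r\beta=4\pi rT_{rr}$,
$\partial_rm=-4\pi r^2T^u{}_u$, and $\partial_um=4\pi r^2T^r{}_u$ become
\be\label{con}
\partial_y\ln\g=k-1,\qquad \partial_yN=1-N-kN-\ka,
\ee
\be\label{Nu}
\partial_uN=-\frac\g2\int(X^2-N^2)\,d\nu .
\ee
We note that $\partial_rm=\frac12\int(X+N)\,d\nu$. Hence $m$ increases with $r$,
and $N\leq1$, as long as $X\geq-N$ for all particles.

The Vlasov equation says that $f$ is constant along the flow in $(y,P)$ of the
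Hamiltonian
\[
-p_u=\frac\g2\Bigl(NP+\frac{L+r^2}P\Bigr).
\]
If it holds together with (\ref{con}), then by the Bianchi identity the angular
field equations hold, and (\ref{Nu}) holds on a whole cone if it holds at one
point of that cone.

Along a particle let $d\tau=\g|du|$, and let a prime denote the derivative with
respect to $\tau$ {\em towards the past}. Hamilton's equations and (\ref{con}) give
\be\label{char}
y'=\frac{X-N}2,\qquad (\ln X)'=\theta(X+N)-(1-N)+\ka-kX .
\ee
If we multiply the Vlasov equation by $P$ and integrate, we obtain
\be\label{ku}
\partial_uk+\partial_y\Bigl(\frac\g2(Nk-\ka)\Bigr)
=-\frac\g2\,(k-3\ka+2\tilde\ka).
\ee
The values $N=X=1/3$, $k=\theta=1$ form a stationary point of these equations.
This is the cluster of circular light orbits, and along it $\g$ does not change
with $y$.

We fix a large number $J_0$ and define for $n\geq1$
\[
J_n=J_0+(\ln n)^{1/4},\quad \d_n=\frac1{J_n},\quad \eta_n=e^{-J_n/2},\quad
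\La_n=\exp\Bigl(\sum_{l\leq n}J_l^{3/2}+e^{J_n^3}\Bigr),
\]
\[
c_1=0,\quad b_n=c_n-J_n,\quad a_n=b_n-J_n^2,\quad c_{n+1}=a_n-2 .
\]
Since $J_n\to\infty$ and $e^{J_n^3}=o(n)$,
\be\label{gain}
|c_n|\geq n-1,\qquad \ln\La_{n+1}=o(|c_n|),\quad n\to\infty .
\ee
Let $0\leq\phi\in C_c^\infty(]1,2[)$ have integral one. Let $0\leq\chi_n\leq1$ be
supported in $[a_n,b_n]$ and equal to one on $[a_n+1,b_n-1]$, with derivatives
bounded uniformly in $n$.

\smallskip\noindent
{\bf The cascade.} Member number $n$ of a cascade is prescribed on a cone $u=u_n$
by $d\nu=k_n(y)h(X,L)\,dX\,dL$, that is, by
\be\label{fdef}
f=\frac{r^2X^2}{2\pi^2(L+r^2)}\,k_n(y)\,h(X,L),
\ee
and on this cone $N=1$ inside the member. It is supported in $a\leq y\leq b$ and
$K\leq L\leq2K$. It also carries a {\em delay} $\eta$, which will fix the distance
between $u_{n-1}$ and $u_n$. There are two kinds of members.
\begin{itemize}
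\item
A {\em shell} with amplitude $s\in[0,1]$ has $(a,b,K,\eta)=(a_n,b_n,\La_n,\eta_n)$ and
\[
k_n=s(1-30\d_n)\chi_n,\qquad
h=\frac1{\d_nK}\,\phi\Bigl(\frac{X-1/3}{\d_n}\Bigr)\phi\Bigl(\frac LK\Bigr).
\]
It is called {\em full} if $s=1$.
\item
A {\em core} has free parameters $b\in[b_{n+1},b_n]$, $K\in[\La_n,\La_{n+1}]$, and
$\eta\in[\eta_n,2\eta_n]$. Moreover, $a=b-1$ and
\[
k_n=k_*\phi(y-b+2),\qquad
h=\frac1{100K}\,\phi\Bigl(\frac X{100}\Bigr)\phi\Bigl(\frac LK\Bigr).
\]
The absolute constant $k_*$ is chosen such that $N=-1$ at $y=b$. The core then has
mass $e^b$, and its outer boundary is trapped.
\end{itemize}
To see that $k_*$ exists let $\bar X\geq100$ be the mean of $X$ with respect to $h$.
By (\ref{con}), $\partial_y(N+\bar X)=1+\bar X-(1+k)(N+\bar X)$. Thus $N(b)=1$ for
$k_*=0$, and $N(b)<-1$ for large $k_*$. Also $N+\bar X>0$, so that $m$ increases
and $N\geq1-2e>-5$ in the core.

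A {\em cascade} consists of members numbered $1,\ldots,n$, where $n\geq2$. Only the
last member may be a core. The first shell is full, and so are all further shells
except possibly the last one.

We will show that each cascade determines a solution, and that the initial data of
these solutions can be arranged into the following family.

\begin{theorem}\label{main}
There is a family $\fn_A$, $A\in[-1,1]$, of smooth, non-negative, spherically
symmetric initial data with $2m/r\leq2/3$ which has the following properties.
\begin{itemize}
\item[{\rm(a)}]
The map $A\mapsto\fn_A$ is continuous into the Schwartz space ${\cal S}(\R^6)$.
All $\fn_A$ are supported in a fixed set
$\{r_{\min}\leq r\leq r_{\max},\ L\geq L_{\min}\}$ with $r_{\min},L_{\min}>0$.
For $A\neq0$ the support is compact, and the solution exists for all $t\geq0$.
\item[{\rm(b)}]
For $A<0$ the solution disperses: $2m/r<2/3$ everywhere, and there is $c>0$ such that
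for large $t$ the region $r\leq ct$ is empty and flat. Nevertheless $2m/r\geq1/2$
on some sphere whose radius tends to zero as $A\to0-$.
\item[{\rm(c)}]
For $A>0$ a black hole of mass $M(A)>0$ forms, and the remaining matter escapes:
the maximal development contains a trapped sphere, and there is $c>0$ such that
for large $t$
\[
f=0\ \mbox{ and }\ m=M(A)\quad\mbox{for}\quad 2M(A)+e^{-ct}\leq r\leq ct .
\]
\item[{\rm(d)}]
The function $M$ is continuous and non-decreasing on $]0,1]$, and
\[
\lim_{A\to0+}M(A)=0 .
\]
\end{itemize}
\end{theorem}

In particular, the mass of a black hole cannot be bounded from below in terms of
$r_{\min}$, $r_{\max}$, $L_{\min}$, the maximum of $2m/r$, and bounds on any number
of weighted $C^j$ norms of the datum.

\smallskip\noindent
{\bf Remarks.} The family is specially designed and is not of the form $A\fn$ used
in \cite{RRS2}. The theorem does not say that type~II behavior is generic, and it is
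consistent with the numerical results for the families tested there. We prove
continuity, but not differentiability, with respect to $A$. The momentum supports are
not bounded uniformly in $A$: the critical datum $\fn_0$ decreases rapidly in $v$,
but its support is not compact. We do not decide whether a mass gap holds when the
data have a common compact support on which $L\geq L_{\min}$.

\section{A cascade of shells---proofs}

The letter $C$ denotes constants which are independent of $J_0$, of $n$, and of the
cascade. We take $J_0$ so large that the finitely many smallness conditions below
hold. By a particle we mean a characteristic in the support of $f$. All particles in
this section have $r\leq e$, so that those of member $n$ satisfy
$1-\theta\leq r^2/\La_n\leq\d_n$.

We will solve the equations in two directions.

\begin{lemma}\label{local}
{\rm(a)} Let $f$ be smooth and compactly supported on the part $y\leq y_0$ of a
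cone, and let $X>1$ on its support at $y=y_0$. Then there is a unique smooth solution
on $y\leq y_0$ for a short time into the past, with $N=1$ near the centre and
$\g(u,y_0)=1$.

{\rm(b)} Let smooth $f,N,\g$ which satisfy (\ref{Nu}) be given on
$\{y=y_0,\ u_-\leq u\leq u_+\}$, and let $f$ be given on $\{u=u_-,\ y\geq y_0\}$,
compatibly at the corner. Let the momenta in the support be confined to a compact set
on which $X\neq N$, and let all particles near $u=u_\pm$ have $X<N$. Then there is a
unique smooth solution for $u_-\leq u\leq u_+$ and small $y-y_0\geq0$ such that no
particles enter through $u=u_+$.
\end{lemma}

\prf
In (a) we have a transport equation in $u$ with an outflow boundary at $y=y_0$.
In (b) we take $y$ as the evolution variable, which is possible since
$du/dy=2/(\g(N-X))$. The particles with $X<N$ then enter through $u=u_-$ and leave
through $u=u_+$, and the others do not meet these boundaries. In both cases the
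coefficients are smooth functions of $\g,N,k,\ka$. These are obtained from $f$ by
integration over a compact set of momenta and by (\ref{con}), so no derivatives are
lost. The usual iteration along characteristics is therefore bounded in $C^j$ and
contracts in $C^0$ on a short interval, and higher regularity propagates on the same
interval.
\prfe

The next lemma reduces all derivative estimates to bounds of order zero. Given
$\La\geq2$, we call a function {\em tame} if for each $j\geq0$ its derivatives of
order $j$ are bounded by $C_j\La^{C_j}$, with $C_j$ independent of $\La$.

\begin{lemma}\label{tame}
Let a smooth solution be given on a subset of $\{|u|\leq\La,\ -\La\leq y\leq1\}$
which meets each cone in an interval containing $y_0$, and let $\g(u,y_0)=1$.
Let $f=\sum_lf_l$, with at most $\La$ terms, where each particle of $f_l$ can be
followed within this set to a cone $u=u_l$. Assume the following.
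\begin{itemize}
\item[{\rm(i)}]
$\g,\,1/\g,\,|N|,\,k,\,\ka\leq\La$, and $1/3\leq X\leq\La$, $1\leq L\leq\La$ on
$\supp f$.
\item[{\rm(ii)}]
Along each particle, $\int(1+|N|+\ka)(1+r^2X/L)\sqrt X\,d\tau\leq\ln\La$.
\item[{\rm(iii)}]
There are numbers $\epsilon_l>0$ with $\epsilon_l\leq\La r^2$ on $\supp f_l$ such that,
on the part of $\supp f_l$ in the cone $u=u_l$, the functions $f_l/\epsilon_l$ and
$\g$ are tame in $(y,P,L)$.
\end{itemize}
Then $f_l/\epsilon_l$, $\g$, and $N$ are tame in $(u,y,P,L)$.
\end{lemma}

\prf
We replace $y$ by $z=\int_{y_0}^y\g\,dy$. The $(u,r)$-part of the metric becomes
$r^2(-G\,du^2+2\,du\,dz)$ with $G=\g^2N+2\partial_uz$. By (\ref{con}),
\[
\partial_zG=\g(1-3N+kN-\ka)+2\partial_u\ln\g .
\]
When we differentiate once more and use (\ref{ku}), the derivatives of the moments
cancel:
\be\label{Gzz}
\partial_z^2G=6N-4+6\ka-2\tilde\ka .
\ee
Let $\vartheta=1/\theta=1+r^2/L$ and $\Pi=P/(\g\sqrt L)$. In the variables $(z,\Pi)$
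the particles move according to the Hamiltonian $(G\Pi+\vartheta/\Pi)/2$, and
\[
\frac1\Pi=\g\sqrt{\theta X},\qquad \partial_z\vartheta=\frac{2r^2}{L\g},\qquad
\partial_z^2\vartheta=\frac{2r^2(3-k)}{L\g^2}.
\]
For a variation $(\d z,\d\Pi)$ of a characteristic put $\xi=\Pi\,\d z$ and
$\zeta=\d\Pi/\Pi$. The linearized equations read
\[
\frac{d\xi}{du}=-\frac{\partial_z\vartheta}{\Pi^2}\,\xi+\frac\vartheta\Pi\,\zeta,\qquad
\frac{d\zeta}{du}=-\Bigl(\frac{\partial_z^2G}{2\Pi}+\frac{\partial_z^2\vartheta}{2\Pi^3}\Bigr)\xi
+\frac{\partial_z\vartheta}{\Pi^2}\,\zeta .
\]
Since $k\leq3\ka$, the coefficients are bounded by $C\g$ times the integrand in (ii).
Hence the linearized flow in $(\d z,\d\Pi)$ between any two points of a particle is
bounded by $C\La^C$.

The functions $f_l/\epsilon_l$ satisfy the required bound of order zero. Suppose that
their derivatives with respect to $(z,\Pi,L)$ of order less than $j$ are bounded as
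required. Since $\epsilon_l/r^2\leq\La$, and since
\[
\partial_zy=1/\g,\quad \partial_z\g=k-1,\quad \partial_zN=(1-N-kN-\ka)/\g,
\]
the same holds for the $z$-derivatives of $k,\ka,\tilde\ka$ of order less than $j$,
and for those of $\g,N$ up to order $j$. By (\ref{Gzz}) we then control
$\partial_z^iG$ for $2\leq i\leq j+1$, and we control $\vartheta$ up to order $j+1$.

The derivatives of order $j$ of the flow from a cone $u$ to the cone $u_l$ solve the
linearized equations with a source. This source is a polynomial in the quantities just
bounded, in $\Pi^{\pm1}$, and in lower derivatives of the flow; it contains neither $G$
nor $\partial_zG$. Variation of constants and (iii) give the bounds of order $j$ for
$f_l/\epsilon_l$. By induction all functions are tame in $(z,\Pi,L)$, and hence in
$(y,P,L)$.

Finally, $\partial_uf_l$ is given by the Vlasov equation, $\partial_uN$ by (\ref{Nu}),
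and $\partial_u\ln\g=\int_{y_0}^y\partial_uk\,dy$ by (\ref{ku}). An induction on the
number of $u$-derivatives completes the proof.
\prfe

In particular, the solutions of Lemma~\ref{local} can be continued as long as the
quantities in (i) and (ii) stay bounded, the matter stays away from the centre, and the
conditions on the support in Lemma~\ref{local} hold uniformly.

We now come to the maximum principle.

\begin{lemma}\label{barrier}
Let a solution be followed into the past. Let $\Xi(u,y)>0$ be Lipschitz and piecewise
smooth, and let $-\Xi<\uN(y)\leq\Xi$. Suppose that $X>\Xi$ for the particles and
$N\geq\uN$ on the lines $y=\mathrm{const}$ where these enter the region under
consideration. Suppose also that a particle with $X=\Xi$, at a point with
$\uN\leq N\leq1$, would satisfy
\be\label{bar}
(\ln\Xi)'<\theta(\Xi+N)-(1-N).
\ee
Then $X>\Xi$ and $N\geq\uN$ throughout the region.
\end{lemma}

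\prf
As long as $X\geq\Xi$ for all particles, (\ref{Nu}) shows that $N$ does not decrease
towards the past where $|N|\leq\Xi$. Hence $\uN\leq N\leq1$. Suppose that there is a
first time at which some particle has $X=\Xi$. Its value of $X$ is the smallest one
present at that point, so $\ka-kX\geq0$. By (\ref{char}) and (\ref{bar}),
$(\ln X)'>(\ln\Xi)'$ there, which is a contradiction.
\prfe

If $\Xi$ depends only on $y$ and $\sigma=\partial_y\ln\Xi$, then the right hand side of
(\ref{bar}) exceeds the left hand side by
\be\label{margin}
(\theta-\sigma/2)\,\Xi+(\theta+1+\sigma/2)\,N-1 .
\ee
For $-2\leq\sigma\leq3/2$ and $\theta\geq3/4$ this is at least $(2\theta+1)\uN-1$.
This is the origin of the critical value $N=1/3$. The shells are tuned so that they
stay just above it:

\begin{lemma}\label{Nlow}
Let $\d>0$ be small. Suppose that on an interval $[y_0,y_1]$ of a cone
$N(y_0)\geq9/10$ and
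\[
\ka\leq\Bigl(\frac13+3\d\Bigr)k+\d,\qquad
\int_{\bar y}^yk\,dy\leq(1-30\d)(y-\bar y)+2\d\quad\mbox{for}\ \bar y\leq y .
\]
Then $N\geq1/3+6\d$ on this interval.
\end{lemma}

\prf
By (\ref{con}), $Y=N+1/3+3\d$ satisfies $\partial_yY\geq4/3+2\d-(1+k)Y$. Hence
\[
Y\geq e^{-2\d}\min\Bigl\{Y(y_0),\frac{4/3+2\d}{2-30\d}\Bigr\}
\geq e^{-2\d}\Bigl(\frac23+11\d\Bigr)\geq\frac23+9\d .
\]
\prfe

Pointwise bounds on the sources come from the conservation of $f$. By (\ref{fdef}), a
particle of member $n$ which is at radius $r_0$ on its cone $u_n$ has
$f\leq CJ_nr_0^2K^{-2}$. Suppose that at some point all particles of this member have
$r_0\leq R$ and $X_-\leq X\leq X_+$. Then their contribution to $\ka$ is at most
\be\label{dens}
CJ_n\,\frac{R^2}{r^2}\,\ln\frac{X_+}{X_-} .
\ee

Next we follow a single member into the past.

\begin{lemma}\label{single}
Let member number $n$ be prescribed on the cone $u=0$, and write $J=J_n$, $c=c_n$.
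Then there is a unique smooth solution on $\{u\leq0,\ y\leq c\}$ with $\g(u,c)=1$, and
it has the following properties.
\begin{itemize}
\item[{\rm(a)}]
All particles stay in $y\geq a-1$ and satisfy $1/3<X\leq300\,e^{4(y-a+1)}$. They leave
through $y=c$ at times $|u|\leq CJ^2e^{-J}$, and there $X\geq e^{3J/2}/3$. At earlier
times the solution is flat.
\item[{\rm(b)}]
$-5\leq N\leq1$ and $N(u,c)\geq9/10$. For a shell, $N>1/3$.
\item[{\rm(c)}]
$\g,\,1/\g,\,k,\,\ka\leq\exp(CJ^2)$ for $a-1\leq y\leq c$.
\end{itemize}
\end{lemma}

\prf
It suffices to prove these bounds a priori, since they allow us to continue the local
solution. Let $\d=\d_n$ and $g=c-b$, so that $J\leq g\leq CJ^2$.

For a shell, Lemma~\ref{Nlow} gives $N\geq1/3+6\d$ at $u=0$. We apply
Lemma~\ref{barrier} with
\[
\uN=\frac13+\frac\d2,\qquad \Xi=\uN\exp\Bigl(\frac32\dist(y,[a,b])\Bigr).
\]
The expression (\ref{margin}) is at least $(3-2\d)\uN-1\geq\d/2$. For a core we take
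$\uN=-5$ and $\Xi=100\exp(\frac32(y-b)_+)$, and (\ref{margin}) is again positive. In both
cases $X>\Xi$ and $N\geq\uN$. Since $\Xi>1$ near $y=a-1$ and near $y=c$, particles there
have $y'>0$. Thus they cannot reach $y=a-1$, and they cannot return through $y=c$. Also
$\Xi(c)\geq e^{3J/2}/3$.

Suppose that a particle is the first to reach the value $X=300\,e^{4(y-a+1)}$. Then
$\ka-kX\leq0$, and $(\ln X)'\leq X+1<4y'$, which is impossible. This proves the upper
bound on $X$.

By (\ref{Nu}) the mass $m(u,c)$ does not increase towards the past. Hence
$1-N\leq2e^{b-y}$, and (b) follows. Let $X_0=1/3$ for a shell and $X_0=100$ for a core.
By (\ref{con}),
\[
k\leq\frac{1-N}{N+X_0}-\partial_y\ln(N+X_0).
\]
The first term on the right is at most $\min\{1,Ce^{b-y}\}$. Thus
$\int_y^ck\,dy\leq(b-y)_++C$, and
\be\label{gam}
C^{-1}e^{c-\max\{y,b\}}\leq\g\leq e^{c-y}.
\ee
Together with (\ref{dens}) this proves (c).

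It remains to bound the time of exit. For a shell we apply Lemma~\ref{barrier} once more,
with $\Xi$ replaced by $\max\{\Xi,\omega\}$, where
\[
\omega(u)=\min\Bigl\{2,\ \frac13\exp\bigl(\alpha\d e^g|u|\bigr)\Bigr\}.
\]
Where $\omega\geq\Xi$ we have $y\leq b+2$, and hence $\g\geq e^g/C$. For a small absolute
constant $\alpha>0$ it follows that $(\ln\omega)'<\d/2$, so (\ref{bar}) holds. Therefore
$X>2$ for $|u|\geq CJe^{-g}$. For a core this is true from the start. From then on
\[
\Bigl|\frac{du}{dy}\Bigr|\leq\frac4{\g X}\leq Ce^{-g}e^{-(y-b)_+/2}
\]
by (\ref{gam}), and integration over $[a-1,c]$ completes the proof.
\prfe

We now assemble the members. We define the zones $Z_l=[c_{l+1},c_l]$ for $l\geq2$ and
$Z_1=[c_2,1]$, and we call $u_{i-1}\leq u\leq u_i$ the $i$-th strip. In the $i$-th strip,
member $i$ has to cross the zones of all earlier shells. We know the state of these shells
before the crossing, and we know the state of member $i$ after it. Since the former move
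outwards and the latter moves inwards, both are initial data for an evolution in $y$.

\begin{lemma}\label{cascade}
Each cascade with $n$ members determines a smooth solution on
\[
{\cal R}=\{u\leq u_1,\ y\leq0\}\cup\{u_1\leq u\leq u_n,\ y\leq1\}
\]
in which member $i$ takes its prescribed form on the cone $u_i$. For $i\geq2$ its delay
equals $\int_{u_{i-1}}^{u_i}\g(u,c_i)\,du$, and it does not reach the cone $u_{i-1}$. The
solution for $u\leq u_i$ depends only on the first $i$ members. Moreover:
\begin{itemize}
\item[{\rm(a)}]
For $u\geq u_l$ the particles of shell $l$ satisfy $a_l\leq y\leq b_l+1$ and
$1/3\leq X\leq1/3+3\d_l$.
\item[{\rm(b)}]
For $u\geq u_l$ and in the zone $Z_l$ of a shell, $N\geq1/3+6\d_l$ and $k+\ka\leq C$. In the
part $y\geq c_l$ of this zone, $N\geq9/10$.
\item[{\rm(c)}]
Let $u_1=0$ and $\g(u,1)=1$. Then $u_n\leq4\eta_1$. For each $i\geq2$ the assumptions of
Lemma~\ref{tame} hold with $\La=2\La_{i+1}$ on the union of the strips $l=2,\ldots,i$, where
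the $l$-th strip is restricted to $y\geq a-1$. Here $f_l$ is member $l$, the numbers $a,b$
are those of this member, and $\epsilon_l=e^{2b}$.
\end{itemize}
\end{lemma}

\prf
We use induction on $n$. The first member is given by Lemma~\ref{single}, and we extend it by
vacuum on the cone $u_1$. Suppose that the solution has been constructed for $u\leq u_{n-1}$.
On the last cone it is flat for $y\leq c_n+1$.

In the $n$-th strip we temporarily normalize $\g(u,c_n)=1$ and put $u_n=u_{n-1}+\eta$. For
$y\leq c_n$ we insert the solution of Lemma~\ref{single}. It is flat for
$u\leq u_{n-1}+3\eta_n/4$, because $CJ_n^2e^{-J_n}\leq\eta_n/4$. For $y\geq c_n$ we use
Lemma~\ref{local}\,(b). We call the particles of member $n$ fast and all others slow.
Consider an interval of $y$ on which this solution exists and satisfies (a) and
\be\label{frozen}
\Bigl|\int_{c_{l+1}}^y\bigl(k(u,\cdot)-k_l\bigr)\,dy\Bigr|\leq\d_l,
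\qquad y\in Z_l,\ u\geq u_l,\ l<n,
\ee
and on which the fast particles satisfy
\be\label{fast}
u\geq u_{n-1}+\eta_n/4,\qquad e^{J_n}\leq X\leq600\,e^{4(y-a+1)}.
\ee
The corresponding statements for the earlier strips, and the estimates derived from them
below, are part of the induction hypothesis. We show that the assumed bounds improve.

{\em The sources and $N$.} The slow particles in $Z_l$ belong to shell $l$ and move
outwards. By (a) and (\ref{dens}) they contribute at most $C$ to $k+\ka$. Since
$y-b\geq J_n$, the fast particles contribute at most
\[
CJ_ne^{2(b-y)}(J_n^2+y-b)\leq e^{-J_n}\leq\d_l .
\]
Suppose that $N(u,c_{l+1})\geq9/10$, which for $l=n-1$ holds by Lemma~\ref{single}. Then
Lemma~\ref{Nlow} and (\ref{frozen}) give $N\geq1/3+6\d_l$ in $Z_l$. For $y\geq b_l+1$ only fast
particles are present in $Z_l$, so $\partial_y(1-N)\leq-(1-N)+\d_l$. Hence $N\geq9/10$ for
$y\geq c_l$, and we can pass to the next zone. This proves (b). In particular $X-N$ stays
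away from zero for all particles.

{\em The earlier shells hardly change.} Let $\g_l=\g/\g(u,c_{l+1})$. By (\ref{con}) and
(\ref{frozen}),
\be\label{profile}
\Bigl|\ln\g_l+\int_{c_{l+1}}^y(1-k_l)\,dy\Bigr|\leq\d_l\quad\mbox{in}\ Z_l .
\ee
Since $k_l\leq1$, and $k_l=0$ on $[b_l,c_l]$, we have $\g_l\leq2$ in $Z_l$ and $\g_l\leq1/2$ for
$y\geq c_l$. The $i$-th strip, $i>l$, thus contributes at most $2\eta_i2^{l+1-i}$ to the
integral $\int\g(u,c_{l+1})\,du$. Therefore
\be\label{short}
\int_{u_l}^{u_n}\g(u,c_{l+1})\,du\leq4\eta_l .
\ee
Integrating (\ref{ku}) in $y$ we find
\be\label{gu}
|\partial_u\ln\g_l|=\Bigl|\partial_u\int_{c_{l+1}}^yk\,dy\Bigr|\leq CJ_l^2\,\g(u,c_{l+1})
\quad\mbox{in}\ Z_l .
\ee
On the cone $u_l$ we have $k=k_l$ in $Z_l$. So the left hand side of (\ref{frozen}) is at
most $CJ_l^2\eta_l\leq\d_l/2$. By (\ref{short}), a particle spends a time $\tau\leq8\eta_l$ in
$Z_l$ after $u_l$. By (\ref{char}) the values of $y$ and $X$ of a slow particle change by at most
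$C\eta_l\leq\d_l/2$. As these particles move outwards, (a) is improved.

{\em The fast particles stay fast.} For them $d\ln X/dy\leq2(X+1+\ka)/(X-1)\leq4$, which improves
the upper bound in (\ref{fast}). In $Z_l$, equations (\ref{con}) and (\ref{char}) give
\[
\bigl(\ln(\g_l\sqrt X)\bigr)'=-\frac{\partial_u\ln\g_l}\g
+\frac12\Bigl((2+\theta-k)N-1+\ka-(1-\theta)X\Bigr).
\]
Here $X\,d\tau\leq4\,dy$ and $1-\theta\leq r^2/\La_n$. By (\ref{short}) and (\ref{gu}), the quantity
$\ln(\g_l\sqrt X)$ changes by at most one while the particle is in $Z_l$.

Let $\Phi(y)=\int_{c_n}^y(1-\sum_{l<n}k_l)\,dy$, and let $X_c\geq e^{3J_n/2}/3$ be the value of $X$
at $y=c_n$. We add up the above changes and the errors in (\ref{profile}) over the zones. For
$y\in Z_l$ this yields
\be\label{blue}
|\ln\g+\Phi(y)|\leq n-l,\qquad \Bigl|\frac12\ln\frac X{X_c}-\Phi(y)\Bigr|\leq2(n-l),
\ee
where $\Phi(y)\geq J_0(n-l-1)$. Consequently
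\be\label{lag}
X\geq C^{-1}4^{n-l}e^{3J_n/2},\qquad
\Bigl|\frac{du}{dy}\Bigr|\leq\frac4{\g X}\leq C\,2^{l-n}e^{-3J_n/2}.
\ee
The length of $Z_l$ is at most $CJ_n^2$. Along a fast particle, $u$ therefore decreases by at
most $CJ_n^2e^{-3J_n/2}\leq\eta_n/4$ in total. Hence (\ref{fast}) is improved, and the solution
exists up to $y=1$.

We now relabel the cones such that $\g(u,1)=1$. The pieces fit together smoothly, since the
equations determine all derivatives transversal to $u=u_{n-1}$ and to $y=c_n$ from the data
there. If member $n$ is a shell, then (a) and (b) for $l=n$ hold on the cone $u_n$ by definition,
by Lemma~\ref{Nlow}, and by (\ref{con}).

{\em Proof of {\rm(c)}.} The bound on $u_n$ follows from (\ref{short}), as $\g(u,c_2)\geq\g(u,1)$.
For a full shell $\int_{Z_l}(1-k_l)\,dy\leq32J_l$, and at most one shell is not full. Hence
\be\label{Phi}
\Phi(1)\leq32\sum_{l<n}J_l+CJ_n^2 .
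\ee
By (\ref{blue}) and Lemma~\ref{single}, the quantities $\g^{\pm1}$, $k$, $\ka$, and $X$ in the
$n$-th strip are at most
\[
\exp\Bigl(C\sum_{l\leq n}J_l+CJ_n^2\Bigr)\leq e^{-2}\La_n .
\]
This gives (i), and also $r^2X\leq L$ for all particles.

For a particle of member $n$ we split the integral in (ii) into three parts. The part in
$y\leq c_n$, $u\leq u_n$ is at most $\exp(CJ_n^2)$ by Lemma~\ref{single}. The part in $y\geq c_n$ is
at most $C\int X^{-1/2}dy\leq CJ_n^2$ by (\ref{lag}). The part with $u\geq u_n$, which occurs if further
members follow, is at most $C$ by (\ref{short}). The sum is less than $\ln\La_n$. Finally, (iii)
follows from (\ref{fdef}), from $\partial_y\ln\g=k_l-1$, and from $b-a\leq J_l^2$.
\prfe

Estimate (\ref{Phi}) expresses the blue shift. The radius $e^{c_n}$ is smaller than one by a
factor of about $\exp\sum J_l^2$, while $\g$ changes only by a factor $\exp(C\sum J_l+CJ_n^2)$.
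We can now read off the initial data.

\begin{lemma}\label{data}
The region $\cal R$ contains a slice $\Sigma$ of constant Schwarzschild time which runs from the
centre to the cone $u_n$. The induced datum, extended by vacuum, is smooth, has compact support, and
satisfies $2m/r<2/3$. It has the form $\fn=\sum_{i\leq n}\fn_i$, where $\fn_i$ depends only on the
first $i$ members, and depends continuously on their parameters. Its support lies in
$\{e^{a_1-1}\leq r\leq e,\ L\geq\La_1\}$. For $i\geq2$ and all $j$,
\be\label{small}
\bigl\|(1+|v|^2)^j\fn_i\bigr\|_{C^j(\R^6)}\leq C_j\,\La_{i+1}^{C_j}\,e^{2c_i}.
\ee
\end{lemma}

\prf
Slices of constant Schwarzschild time are orthogonal to the lines $r=\mathrm{const}$, and so they solve
$du/dy=1/(\g N)$. Let $\Sigma=\{u=U(y)\}$ be the slice through $(u,y)=(u_1,0)$.

For $y\leq0$ it lies in the region $u\leq u_1$, where $N>1/3$. It meets all particles of the first shell,
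and it reaches the centre through the flat interior. For $0\leq y\leq1$ we have $\g\leq e$ and
$9/10\leq N\leq1$. Since $u_n\leq4\eta_1$, the slice crosses all strips before $y=1$. In the $i$-th
strip it meets the particles of member $i$ and no others, and by (\ref{PX}),
\[
\fn_i(x,v)=f_i\Bigl(U(y),\,y,\,\frac{r(E+w)}{\sqrt N},\,L\Bigr),\qquad 1\leq r\leq e .
\]
By Lemmas~\ref{tame} and \ref{cascade}\,(c) the functions $e^{-2b}f_i$, $N$, and $U$ are tame there, with
$\La=2\La_{i+1}$. By (\ref{PX}), $E\leq C\La^2$ on the support. Since $b\leq c_i$, this proves
(\ref{small}).

For fixed $i$ all derivative bounds are uniform in the parameters. Continuous dependence therefore follows
from the Arzel\`a-Ascoli theorem and the uniqueness in Lemma~\ref{local}.
\prfe

\section{Dispersion and collapse}
\setcounter{equation}{0}

It remains to determine what happens after the last cone. Here the maximum principle is applied forward in
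time.

\begin{lemma}\label{future}
The datum of a cascade launches a solution which exists for all $t\geq0$. Let $M=e^b$ if the last member is
a core, and $M=0$ otherwise. Then there is $c>0$ such that for large $t$ we have $f=0$ and $m=M$ on
$2M+e^{-ct}\leq r\leq ct$. If there is no core, this holds on $0\leq r\leq ct$, and $2m/r<2/3$ everywhere.
\end{lemma}

\prf
Let $[0,T[$ be the maximal existence interval, with $t=0$ on $\Sigma$. The part of $\cal R$ to the future of
$\Sigma$ is the future domain of dependence of the ball $\Sigma\cap\{u\leq u_n\}$. By uniqueness, the part
$u\leq u_n$ of the solution is contained in $\cal R$. In particular the matter there stays away from the
centre, and $N>1/3$ there if the cascade has no core.

Let $R(t)$ be the radius of the cone $u_n$ at time $t$, with $R=0$ after the cone has reached the centre. As
long as $R>0$,
\be\label{Rdot}
\frac{dR}{dt}=-e^{\mu+\lambda}N .
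\ee
If there is a core, then $N$ vanishes on this cone at $r=2M$, while $N>0$ in Schwarzschild coordinates. Hence
$R(t)>2M$. The particles of the core cross the cone at $r\leq M$. Thus the region ${\cal E}=\{r>R(t)\}$
contains only particles of the shells.

We reverse the direction of time in (\ref{PX})--(\ref{char}). Then $X$ is replaced by
\[
X^*=N\,\frac{E+w}{E-w}=\frac{N^2}X ,
\]
and Lemma~\ref{barrier} holds for $X^*$ towards the future, with
\[
\frac{d\tau}{dt}=\frac{2e^{\mu+\lambda}N}{r(X^*+N)} .
\]
By Lemma~\ref{cascade}, the particles of shell $l$ enter $\cal E$ with $X<N$, and hence with
$X^*>N\geq1/3+6\d_l$. The total mass $M_0$ satisfies $2M_0\leq1/10$, since on the cone $u_n$ all matter lies in
$r<1$ and $N\geq9/10$ at $r=1$.

Let $l_*$ be the number of the last shell, and let $I=[a_{l_*},b_1+1]$. For $a_{l_*}-2\leq y\leq0$ we define
\[
\uN=\frac13+\d_{l_*}+\frac{r^2}{\La_1},\qquad \Xi=\min\bigl\{3,\ \uN e^{\dist(y,I)}\bigr\},
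\]
and for $y>0$,
\[
\uN=1-\frac{2M_0}r,\qquad \Xi=2+\frac1r .
\]
The function $\Xi$ is continuous. In $Z_l$ we have $r^2/\La_1\leq\d_l$, so the conditions on entering $\cal E$ are
satisfied. For $y\leq0$ we have $\theta\geq1-r^2/\La_1$, and (\ref{margin}) is at least
$(2\theta+1)\uN-1\geq\d_{l_*}$. For $y>0$ the rest mass of the particles matters, and we use only $\theta\geq0$:
\[
\theta(\Xi+N)-(1-N)-(\ln\Xi)'\geq-\frac{2M_0}r+\frac{\Xi-N}{2r\,\Xi}\geq-\frac1{10r}+\frac1{6r}>0 .
\]
Lemma~\ref{barrier} now gives $X^*>\Xi$ and $N\geq\uN>1/3$.

Near $y=a_{l_*}-2$ we have $\Xi>1$, so particles there move outwards, and none of them gets to this radius. Inside
it, $\cal E$ is empty and $m=M$. Thus all matter stays away from the centre, and $T=\infty$ by \cite{RRS1}.

From now on constants may depend on the cascade. The matter in $\cal E$ lies where $N>1/3$ and $r$ is bounded from
below. Since $\partial_r(\mu+\lambda)\leq2\partial_rm/(rN)$, the function $e^{\mu+\lambda}$ is bounded from below on
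$\cal E$. By (\ref{Rdot}), all particles of the shells have entered $\cal E$ by some time $t_1$. Moreover, $R(t)$
reaches zero in finite time if there is no core, and otherwise $R(t)-2M$ decays exponentially.

For $t\geq t_1$ we replace $\Xi$ by $\max\{\Xi,\omega\}$ with
$\omega(t)=\min\{2,\frac13e^{\alpha(t-t_1)}\}$. Where $\omega\geq\Xi$ we have $y\leq0$, and for a particle with
$X^*=\omega$ the derivative $d\tau/dt$ is bounded from below. So (\ref{bar}) holds if $\alpha>0$ is small. After a
finite time, all particles in $\cal E$ therefore have $X^*>2$, and
\[
\frac{dr}{dt}=e^{\mu+\lambda}N\,\frac{X^*-N}{X^*+N}
\]
is bounded from below by a positive constant. The region between $R(t)$ and these particles is empty and has $m=M$.
\prfe

\noindent
{\bf Proof of Theorem~\ref{main}.}
Let $\fn_i^{\,*}$ be the contribution of the $i$-th member when the first $i$ members are full shells. By
(\ref{small}) and (\ref{gain}) the series
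\[
\fn_0:=\sum_{i=1}^\infty\fn_i^{\,*}
\]
converges in ${\cal S}(\R^6)$. From here on the subscript of $\fn$ denotes the parameter $A$.

For $-1/n\leq A\leq-1/(n+1)$ we use the cascade which consists of $n$ full shells and one further shell. We let the
amplitude of the latter increase from $0$ to $1$ as $A$ increases. A shell of amplitude zero contributes nothing, so
these paths fit together.

For $A>0$ we call a core with number $i$ standard if $(b,K,\eta)=(b_i,\La_i,\eta_i)$. At $A=1/n$ we use $n$ full
shells followed by a standard core. To reach $A=1/(n+1)$, consider the cascade ${\cal C}$ which consists of $n$ full
shells, a shell of amplitude zero, and a standard core with number $n+2$. Its solution has the empty zone $Z_{n+1}$.
By the uniqueness in Lemma~\ref{local}, it coincides with the solution for $n$ full shells followed by a core with
number $n+1$ and parameters
\[
b=b_{n+2},\qquad K=\La_{n+2},\qquad \eta=\eta_{n+1}+\int_{u_{n+1}}^{u_{n+2}}\g(u,c_{n+1})\,du .
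\]
These parameters are admissible, since the integral is at most $\eta_{n+2}$ by (\ref{profile}). As $A$ decreases from
$1/n$ to $1/(n+1)$, we first move the parameters of the standard core linearly to these values. We then raise the
amplitude of shell $n+1$ in $\cal C$ from $0$ to $1$. At the end we have $n+1$ full shells followed by a standard core,
as required.

By Lemma~\ref{data} the resulting map $A\mapsto\fn_A$ is continuous for $A\neq0$. For $0<|A|\leq1/n$ the first $n$
members are full shells. Hence
\[
\bigl\|(1+|v|^2)^j(\fn_A-\fn_0)\bigr\|_{C^j}\leq2C_j\sum_{i>n}\La_{i+1}^{C_j}e^{2c_i},
\]
which tends to zero as $n\to\infty$ by (\ref{gain}). Together with Lemmas~\ref{data} and \ref{future} this proves (a).

For $A<0$ there is no core, and the solution disperses by Lemma~\ref{future}. On the cone $u_n$ of a full shell and for
$a_n+1\leq y\leq b_n-1$,
\[
\partial_yN\leq1-N-(1-30\d_n)(N+1/3).
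\]
This forces $N\leq1/2$ at $y=b_n-1$. Since $b_n\to-\infty$, part (b) follows.

For $A>0$ the outer boundary of the core is a trapped sphere in the future of $\Sigma$, and Lemma~\ref{future} gives (c)
with $M(A)=e^b$. By construction $b$ is a continuous, non-decreasing function of $A$, and $b\leq b_{n+1}$ for
$A\leq1/n$. This proves (d).
\prfe

\begin{thebibliography}{99}

\bibitem{AC}
{\sc A.~Akbarian, M.~W.~Choptuik}.
Critical collapse in the spherically symmetric Einstein-Vlasov model.
{\em Phys.\ Rev.\ D} {\bf 90} (2014), 104023.

\bibitem{AAR}
{\sc E.~Ames, H.~Andr\'easson, O.~Rinne}.
Dynamics of gravitational collapse in the axisymmetric Einstein-Vlasov system.
{\em Class.\ Quantum Grav.} {\bf 38} (2021), 105003.

\bibitem{AKR1}
{\sc H.~Andr\'easson, M.~Kunze, G.~Rein}.
Global existence for the spherically symmetric Einstein-Vlasov system with outgoing matter.
{\em Commun.\ Part.\ Diff.\ Eqns.} {\bf 33} (2008), 656--668.

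\bibitem{AKR2}
{\sc H.~Andr\'easson, M.~Kunze, G.~Rein}.
The formation of black holes in spherically symmetric gravitational collapse.
{\em Math.\ Ann.} {\bf 350} (2011), 683--705.

\bibitem{AR}
{\sc H.~Andr\'easson, G.~Rein}.
A numerical investigation of the stability of steady states and critical phenomena for the
spherically symmetric Einstein-Vlasov system.
{\em Class.\ Quantum Grav.} {\bf 23} (2006), 3659--3677.

\bibitem{Cho}
{\sc M.~W.~Choptuik}.
Universality and scaling in gravitational collapse of a massless scalar field.
{\em Phys.\ Rev.\ Lett.} {\bf 70} (1993), 9--12.

\bibitem{Chr}
{\sc D.~Christodoulou}.
The instability of naked singularities in the gravitational collapse of a scalar field.
{\em Ann.\ of Math.} {\bf 149} (1999), 183--217.

\bibitem{CR}
{\sc S.~Cicortas, I.~Rodnianski}.
On critical collapse in the $(2+1)$-dimensional Einstein-scalar field system.
Preprint (2026), arXiv:2612.15843.

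\bibitem{Ei}
{\sc A.~Einstein}.
On a stationary system with spherical symmetry consisting of many gravitating masses.
{\em Ann.\ of Math.} {\bf 40} (1939), 922--936.

\bibitem{KU}
{\sc C.~Kehle, R.~Unger}.
Extremal black hole formation as a critical phenomenon.
Preprint (2024), arXiv:2402.10190.

\bibitem{MG}
{\sc J.~M.~Mart\'{\i}n-Garc\'{\i}a, C.~Gundlach}.
Self-similar spherically symmetric solutions of the massless Einstein-Vlasov system.
{\em Phys.\ Rev.\ D} {\bf 65} (2002), 084026.

\bibitem{Mo}
{\sc G.~Moschidis}.
A proof of the instability of AdS for the Einstein-massless Vlasov system.
{\em Invent.\ Math.} {\bf 231} (2023), 467--672.

\bibitem{OC}
{\sc I.~Olabarrieta, M.~W.~Choptuik}.
Critical phenomena at the threshold of black hole formation for collisionless matter in spherical symmetry.
{\em Phys.\ Rev.\ D} {\bf 65} (2002), 024007.

\bibitem{Pf}
{\sc K.~Pfaffelmoser}.
Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data.
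{\em J.\ Diff.\ Eqns.} {\bf 95} (1992), 281--303.

\bibitem{RR}
{\sc G.~Rein, A.~D.~Rendall}.
Global existence of solutions of the spherically symmetric Vlasov-Einstein system with small initial data.
{\em Commun.\ Math.\ Phys.} {\bf 150} (1992), 561--583.

\bibitem{RRS1}
{\sc G.~Rein, A.~D.~Rendall, J.~Schaeffer}.
A regularity theorem for solutions of the spherically symmetric Vlasov-Einstein system.
{\em Commun.\ Math.\ Phys.} {\bf 168} (1995), 467--478.

\bibitem{RRS2}
{\sc G.~Rein, A.~D.~Rendall, J.~Schaeffer}.
Critical collapse of collisionless matter: A numerical investigation.
{\em Phys.\ Rev.\ D} {\bf 58} (1998), 044007.

\bibitem{ReRo}
{\sc G.~Rein, T.~Rodewis}.
Convergence of a particle-in-cell scheme for the spherically symmetric Vlasov-Einstein system.
{\em Indiana Univ.\ Math.\ J.} {\bf 52} (2003).

\bibitem{RV}
{\sc A.~D.~Rendall, J.~J.~L.~Vel\'azquez}.
A class of dust-like self-similar solutions of the massless Einstein-Vlasov system.
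{\em Ann.\ Henri Poincar\'e} {\bf 12} (2011), 919--964.

\bibitem{Ri}
{\sc H.~Ringstr\"om}.
{\em On the Topology and Future Stability of the Universe}.
Oxford University Press (2013).

\end{thebibliography}
\end{document}
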